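# Dynamical Localization above the Percolation Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Anderson Hamiltonian on the open subgraph of Bernoulli bond percolation, with an i.i.d. potential that has a bounded, compactly supported density. For an arbitrarily weak potential, we prove dynamical localization on the whole spectrum as soon as long open connections are sufficiently unlikely. Consequently, on $\mathbb Z^d$ for every $d\ge2$, and on every quasi-transitive graph with $p_c<1$, the quantum percolation threshold of this model is strictly larger than the classical one. For an interval of supercritical parameters, the infinite cluster has pure point spectrum and all moments of the position stay bounded in time. The result persists when closed bonds are replaced by weak ones.

## 1 Introduction

A classical particle can cross a randomly diluted lattice as soon as the concentration $p$ of bonds exceeds the percolation threshold $p_c$. The corresponding question for a quantum particle goes back to de Gennes, Lafore and Millot [GLM] and is known as quantum percolation. Interference is expected to keep all states localized up to a second threshold $p_q>p_c$, see [SAH], and [UV] for numerical work in three dimensions. There would then be a regime in which a random walk diffuses on the infinite cluster [B] while a wave packet on the same cluster does not spread.

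Most rigorous work on the supercritical phase concerns finitely supported eigenfunctions and the density of states, see [V], [BSV]. The paper [V] also studies the mixed Anderson–percolation models, in which the cluster carries a random potential, and proves a Wegner estimate for them. The lack of a localization proof in the percolating regime is noted in [AV]. On regular trees, Becker and Oltman [BO] recently excluded absolutely continuous spectrum for the adjacency operator on an interval above $p_c$. They make no claim about point spectrum or dynamics.

In the presence of a potential, the general theory [AM], [A] gives localization at large disorder or at extreme energies, regardless of the dilution. On the undiluted lattice with a weak uniform potential, recent preprints establish pure point spectrum for $d=2$ [O2] and absolutely continuous spectrum for $d\ge3$ [O1]. To our knowledge, complete localization at weak disorder was not known for any $p>p_c$ in dimension three.

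We prove here that $p_q>p_c$ for the mixed model, at every positive disorder strength and in every dimension $d\geq 2$, with localization in its strong dynamical form. The strategy is the one Joye [J] used for random quantum walks close to a permutation. One starts from a reference operator that splits into finite invariant blocks, and obtains a fractional moment estimate in a finite volume adapted to these blocks. The estimate survives small perturbations, and a geometric resolvent identity propagates it to all distances.

Our reference operator lives on critical percolation, whose blocks are finite but have no typical size. The usual finite volume criteria [ASFH], [J] lose a factor that grows with the boundary of the volume, and critical connection probabilities cannot compensate for it. Two new steps get around this. First, we bound the resolvent by a quantity that is monotone in the percolation configuration. Harris' inequality then yields a criterion of Simon–Lieb type with no boundary factor. Second, we verify this criterion using only the fact that long connections are rare. For this we combine the random volume of Duminil-Copin and Tassion [DT], the ordering of pivotal edges used by Menshikov (see [Gr]), and a local modification in the manner of Aizenman and Grimmett [AG].

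One case is not settled here. Our supercritical interval depends on the law of the potential, and the proof does not cover the adjacency operator with no potential at all. We also do not consider site percolation.

## 2 The Model and Main Result

Let $\mathcal G=(\mathcal V,\mathcal E)$ be an infinite connected graph with degrees at most $\Delta$. Write $\operatorname{dist}$ for its graph distance and $B_r(x)$ for its closed balls. Each edge $e$ is open ($\omega_e=1$) with probability $p$ and closed ($\omega_e=0$) otherwise, independently of the others. Set
$$
\theta_n(p)=\sup_{x\in\mathcal V}\ \mathbb P\big(x\text{ is joined by an open path to a vertex at distance }n\big).
$$
We consider $H=A+V$ on $\ell^2(\mathcal V)$ under the following hypotheses.

**Assumption R.** The potential $(V_x)_{x\in\mathcal V}$ is i.i.d., with a bounded and compactly supported density $\rho$.

**Assumption H($\kappa$).** The operator $A$ is random and self-adjoint, and the pair $(\omega,A)$ is independent of $V$. The diagonal of $A$ is bounded by a deterministic constant, $A(x,y)=0$ if $\operatorname{dist}(x,y)\ge2$, and
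$$
|A(x,y)|\le\max(\omega_{xy},\kappa)\qquad\text{for every edge }xy .
$$

The adjacency operator and the Laplacian of the open subgraph satisfy H(0). They still do after adding a magnetic field or a bounded background potential. For $\kappa>0$, closed bonds may carry a small hopping amplitude.

**Theorem 2.1.** *Given $\Delta$, $\rho$ and $p_0\in(0,1/2)$, there is $\varepsilon>0$ with the following property. Suppose that $p\in[p_0,1-p_0]$ and that $\theta_n(p)<\varepsilon$ for some $n$. Then there is $\kappa>0$ such that, under Assumptions R and H($\kappa$):*

1. *the spectrum of $H$ is almost surely pure point;*

2. *almost surely, for all $o\in\mathcal V$, all $q\ge0$ and all finitely supported $\psi$,*
$$\sup_{t\in\mathbb R}\big\|\operatorname{dist}(o,\cdot)^q\,e^{-itH}\psi\big\|<\infty;$$

3. *for some $\mu>0$,*
$$\sup_{x\in\mathcal V}\sum_{y\in\mathcal V}e^{\mu \operatorname{dist}(x,y)}\ \mathbb E\Big[\sup_{f\in C(\mathbb R),\ \|f\|_\infty\le1}|\langle\delta_x,f(H)\delta_y\rangle|\Big]<\infty .$$

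To apply the theorem above $p_c$ we use the following result.

> **(C)** On a connected, locally finite, quasi-transitive graph with $p_c<1$, Bernoulli bond percolation at $p=p_c$ almost surely has no infinite cluster.

This is classical for $\mathbb Z^2$ and in high dimensions [Gr]. For $\mathbb Z^d$ with any $d\ge2$ it was proved in 2026, following the reduction of Kozma and Nitzan [KN]; see the formal proof [L], and also [O3] for $d=3$. The general statement is the main result of [O4]. We use (C) only in the next corollary.

**Corollary 2.2.** *Let $\mathcal G$ be $\mathbb Z^d$ with $d\ge2$, or any quasi-transitive graph with $p_c<1$, and let $\rho$ be as in Assumption R. There are $p_1>p_c$ and $\kappa>0$ such that statements 1–3 hold for all $p\le p_1$ and all $A$ satisfying H($\kappa$).*

**Proof.** Since $0<p_c<1$, we can choose $p_0$ with $p_0<p_c<1-p_0$. There are finitely many orbits of vertices, so (C) gives $\theta_n(p_c)<\varepsilon$ for some $n$, and $\theta_n$ is continuous in $p$. Hence Theorem 2.1 applies at some $p_1>p_c$. In the monotone coupling, H($\kappa$) at a parameter $p\le p_1$ implies H($\kappa$) at $p_1$. ∎

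**Remark 2.3.** Define $p_q$ as the supremum of those $p$ up to which $H$ almost surely has pure point spectrum. The corollary states that $p_q>p_c$. It applies, for example, to a potential uniform on $[-\lambda,\lambda]$ on $\mathbb Z^3$, for every $\lambda>0$.

**Remark 2.4.** Theorem 2.1 needs no symmetry or volume growth assumption on $\mathcal G$. It also needs no rate of decay for $\theta_n$.

Theorem 2.1 follows from a fractional moment estimate. Let $H_\Lambda$ denote the restriction of $H$ to a finite set $\Lambda$.

**Theorem 2.5.** *Under the hypotheses of Theorem 2.1, there are $\mu>0$ and a symmetric function $\tau$ on $\mathcal V\times\mathcal V$ such that*
$$
\sup_x\sum_y e^{\mu\operatorname{dist}(x,y)}\tau(x,y)<\infty,\qquad
\mathbb E\,|(H_\Lambda-z)^{-1}(x,y)|^{1/8}\le\tau(x,y)
$$
*for all finite $\Lambda$, all $x,y\in\Lambda$ and all $z$ with $\operatorname{Im}z>0$.*

Section 3.1 introduces the monotone bound and shows that long unbranched paths damp it. Section 3.2 finds a finite volume in which connections to the boundary that cross few such paths are rare. Sections 3.3 and 3.4 turn this into Theorem 2.5, and Section 3.5 deduces Theorem 2.1.

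## 3 Proofs

Throughout, $s=1/8$ and $\mathbb E_V$ is the average over the potential. An edge *touches* a set $\sigma\subset\mathcal V$ if it has at least one endpoint in $\sigma$. We write $\partial\sigma$ for the set of ordered pairs $(u,v)$ of neighbours with $u\in\sigma$ and $v\notin\sigma$. A *bridge* of a graph is an edge that lies on no cycle.

### 3.1 A Monotone Bound on the Resolvent

A *weight* is a function $w:\mathcal E\to[0,1]$, extended by zero to pairs that are not edges. Let $\mathcal A(w)$ be the class of matrices $K$, indexed by an arbitrary finite set $\Lambda\subset\mathcal V$, such that
$$
K(x,y)=\overline{K(y,x)},\quad |K(x,y)|\le w_{xy}\quad(x\ne y),\qquad \operatorname{Im}K(x,x)<0 .
$$
For such $K$, the matrix $G=(K+V)^{-1}$ exists and has positive definite imaginary part. We extend $G$ by zero outside $\Lambda$. For $D\subset\mathcal V$, we write $G_D$ for the inverse of the restriction of $K+V$ to $\Lambda\cap D$. Define
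$$
\Phi_w(x,y)=\sup_{K\in\mathcal A(w)}\mathbb E_V|G(x,y)|^s .
$$
This function is increasing in $w$. It is symmetric in $x,y$, because $\mathcal A(w)$ is stable under transposition. We denote by $w\setminus\sigma$ the weight obtained by setting $w$ to zero on all edges touching $\sigma$.

We begin with the standard a priori bound [AM], [G], in the form needed here.

**Lemma 3.1.** *There is $c_0\ge1$, depending only on $\rho$, such that the average of $|G(x,y)|^t$ over $V_x$ and $V_y$ alone is at most $c_0$. This holds for all $0<t\le1/2$, all $K$ as above and all $x,y$. In particular $\Phi_w\le c_0$.*

**Proof.** It suffices to take $t=1/2$. For $x=y$ we have $G(x,x)=(\alpha+V_x)^{-1}$ with $\alpha$ independent of $V_x$, and the claim is clear.

For $x\neq y$, the compression of $G$ to $\{x,y\}$ is $(M+m)^{-1}$. Here $m=(V_x+V_y)/2$, and $M$ is a $2\times2$ matrix with negative imaginary part that depends on $V_x,V_y$ only through $V_x-V_y$. In a suitable orthonormal basis $M=\begin{pmatrix}\alpha&\beta\\0&\gamma\end{pmatrix}$, and the sign condition gives
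$$|\beta|^2\le4\operatorname{Im}\alpha\operatorname{Im}\gamma\le4|\alpha+m|\,|\gamma+m|.$$
Hence $\|(M+m)^{-1}\|\le2|\alpha+m|^{-1}+2|\gamma+m|^{-1}$. Take the square root and integrate first over $m$, then over $V_x-V_y$. Both variables range over bounded intervals. ∎

The next lemma is one-dimensional localization, uniformly in the background. The use of a unitary representation goes back to Furstenberg, see also [SVW].

**Lemma 3.2.** *Let $\lambda_\ell$ be the supremum of $\mathbb E_V|G(1,\ell)|^s$ over all matrices $K$ as above on a path $1,\dots,\ell$, with nearest neighbour entries of modulus at most $1$ and no other off-diagonal entries. Then $\lambda_\ell\to0$ as $\ell\to\infty$.*

**Proof.** If a hopping term vanishes, then $G(1,\ell)=0$. Otherwise a diagonal unitary conjugation makes $t_j=K(j,j+1)\in(0,1]$, and $G$ becomes symmetric. Put $t_0=t_\ell=1$, $a_j=K(j,j)$, and
$$
L(v)=\begin{pmatrix}1&0\\v&1\end{pmatrix},\quad U(v)=\begin{pmatrix}1&v\\0&1\end{pmatrix},\quad D_j=\begin{pmatrix}0&-1/t_j\\t_j&0\end{pmatrix}.
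$$
The matrix $T_j=D_jL(a_j+V_j)\in SL_2(\mathbb C)$ sends $(\psi_j,t_{j-1}\psi_{j-1})$ to $(\psi_{j+1},t_j\psi_j)$ whenever $\psi$ solves the homogeneous equation at $j$. Applying $T=T_\ell\cdots T_1$ to the last and first columns of $G$ gives
$$
T\begin{pmatrix}G(1,\ell)&G(1,1)\\0&-1\end{pmatrix}=\begin{pmatrix}-1&0\\G(\ell,\ell)&G(1,\ell)\end{pmatrix}.
$$
Therefore $|G(1,\ell)|\le Z^2/\|T\|$, where $Z=1+|G(1,1)|+|G(\ell,\ell)|+|G(1,\ell)|$. By the Cauchy–Schwarz and Jensen inequalities and Lemma 3.1,
$$
\mathbb E_V|G(1,\ell)|^{1/8}\le(1+3c_0)^{1/2}\big(\mathbb E_V\|T\|^{-4}\big)^{1/32}. \tag{3.1}
$$

Let $\pi(g)F=F\circ g^{-1}$ be the unitary representation of $SL_2(\mathbb C)$ on $L^2(\mathbb C^2)$, and let $F_0$ be the normalized indicator function of the unit ball. The image of this ball under $T$ contains the ball of radius $\|T^{-1}\|^{-1}=\|T\|^{-1}\le 1$. Hence
$$
\mathbb E_V\|T\|^{-4}\le\mathbb E_V\langle F_0,\pi(T)F_0\rangle\le\|\mathbb E_V\pi(T)\|. \tag{3.2}
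$$
Since $L(v)D_j=D_jU(-v/t_j^2)$, the product $T_{j+1}T_j$ equals $U(-V_{j+1}/t_j^2)L(V_j)$ multiplied on each side by a deterministic element of $SL_2(\mathbb C)$. Set
$$P=\mathbb E_V\pi(L(V_j)),\qquad P'=\mathbb E_V\pi(U(-V_{j+1}/t_j^2)).$$
We claim that $\|P'P\|\le1-\gamma$ for some $\gamma>0$ depending only on $\rho$. By independence, (3.2) is then at most $(1-\gamma)^{\lfloor\ell/2\rfloor}$, and the lemma follows from (3.1).

Suppose that $\|F\|=1$ and $\|P'PF\|>1-\gamma$, and put $F_1=PF$. Let $\xi$ be the difference of two independent variables with density $\rho$, and choose $b>0$ with $\mathbb P(|\xi|\ge b)\ge1/2$. We have
$$
\mathbb E\|\pi(L(\xi))F-F\|^2=2(1-\|F_1\|^2)\le4\gamma,
$$
$$
\mathbb E\|\pi(U(\xi/t_j^2))F_1-F_1\|^2=2(\|F_1\|^2-\|P'F_1\|^2)\le4\gamma .
$$
The contraction $P$ commutes with $\pi(L(v))$. So there are $v,v'$ of modulus at least $b$ such that $\pi(L(v))$ and $\pi(U(v'))$ each move $F_1$ by at most $\sqrt{8\gamma}$.

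Let $m=\lceil2/b\rceil$, $g=L(mv)$ and $X=\{\zeta\in\mathbb C^2:|\zeta_1|>|\zeta_2|\}$. Since $|mv|\ge2$, the sets $X$, $gX$ and $g^2X$ are disjoint. One of them carries at most a third of $\|F_1\|^2$, so
$$\|1_XF_1\|\le3^{-1/2}+2m\sqrt{8\gamma}.$$
Using $U(mv')$, the same bound holds on $\{|\zeta_2|>|\zeta_1|\}$. Thus $(1-\gamma)^2\le2(3^{-1/2}+2m\sqrt{8\gamma})^2$, which is false for small $\gamma$. ∎

We now fix $\ell\ge2$, depending only on $\rho$, such that
$$
c_0\lambda_\ell\le 1/2. \tag{3.3}
$$
The following rules remove a whole set of vertices at once. The first is a block version of the self-avoiding expansion of [AM].

**Lemma 3.3.** *Let $\sigma$ be finite and $y\notin\sigma$.*

(i) *If $x\in\sigma$, then*
$$\Phi_w(x,y)\le c_0\sum_{(u,v)\in\partial\sigma:\ w_{uv}>0}\Phi_{w\setminus\sigma}(v,y).$$

(ii) *Let $\sigma=(b_1,\dots,b_\ell)$ be a path. Suppose that the only edges of positive weight touching $\sigma$ are its own edges and one edge $b_\ell v$ with $v\notin\sigma$. Then $\Phi_w(b_1,y)\le\lambda_\ell\,\Phi_{w\setminus\sigma}(v,y)$.*

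(iii) *If $x\notin\sigma$ and only one edge of positive weight joins $\sigma$ to its complement, then $\Phi_w(x,y)\le\Phi_{w\setminus\sigma}(x,y)$.*

**Proof.** For $x\in\sigma$, the resolvent identity reads
$$
G(x,y)=-\sum_{(u,v)\in\partial\sigma}G(x,u)K(u,v)G_{\sigma^c}(v,y). \tag{3.4}
$$
The last factor does not depend on the potential in $\sigma$. Subadditivity of $t\mapsto t^s$ and Lemma 3.1 give (i).

In case (ii), we may assume $\sigma\subset\Lambda$, since otherwise $G(b_1,y)=0$. The sum (3.4) has a single term. By the Schur complement formula, $G(b_1,b_\ell)$ is the Green function of the path $\sigma$, with $-|K(b_\ell,v)|^2G_{\sigma^c}(v,v)$ added to its last diagonal entry. This addition has non-positive imaginary part and does not depend on the potential in $\sigma$. Lemma 3.2 therefore applies conditionally on the potential outside $\sigma$.

In case (iii), eliminating $\sigma$ by a Schur complement changes one diagonal entry outside $\sigma$, again by a number with non-positive imaginary part. Conditionally on the potential in $\sigma$, the resulting matrix belongs to $\mathcal A(w\setminus\sigma)$. ∎

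### 3.2 Finite Volume Restrictions

Fix a vertex $x$. Call a family $\mathcal P$ *admissible* if it consists of induced paths of $\mathcal G$ with $\ell$ vertices, at mutual distance at least $2$. A path $P\in\mathcal P$ with $x\notin P$ is a *wire* of $\omega$ if

- its own edges are open,
- each of its two end vertices has exactly one further open edge, and
- all other edges touching $P$ are closed.

The outer endpoints of the two further edges are the *terminals* of the wire. They belong to no path of $\mathcal P$.

Let $S$ be a finite set containing $x$, and let $W$ be the open cluster of $x$ in the subgraph induced by $S$. An *isthmus* is a wire that lies in $W$ together with its terminals, and whose edges are bridges of $W$. Deleting the vertices of all isthmuses splits $W$ into connected *pieces*. The pieces are the nodes of a tree whose edges are the isthmuses, and we root this tree at the piece containing $x$.

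If $u$ lies in a piece, let $N_u$ be the number of isthmuses between the root and that piece. Equivalently, $N_u$ counts the isthmuses that meet every open path from $x$ to $u$ in $S$. If $(u,v)\in\partial S$ is open and $u\in W$, then $u$ does lie in a piece. We may thus define
$$
a(u,v)=\mathbb E\big[\omega_{uv}\,1_{\{u\in W\}}\,2^{-N_u}\big],\qquad
\varphi_x(S,\mathcal P)=\sum_{(u,v)\in\partial S}a(u,v).
$$
These quantities involve only the edges touching $S$. Without the factor $2^{-N_u}$, the sum is the one considered in [DT], which is at least $1$ for every $S$ when $p\geq p_c$ on $\mathbb Z^d$. With this factor it can be made small.

**Proposition 3.4.** *There is $c_1=c_1(\Delta,\ell,p_0)$ with the following property. If $p\in[p_0,1-p_0]$ and $\theta_n(p)\le1/c_1$, then for every $x$ there are an admissible family $\mathcal P$ and a set $S$ with $x\in S\subset B_{n+\ell+2}(x)$ such that*
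$$\varphi_x(S,\mathcal P)\le c_1\theta_n(p).$$

**Proof.** We choose $\mathcal P$ and $S$ at random. Mark each vertex with probability $1/2$, independently of everything else. Let $\mathcal P$ consist of the connected components of the marked set that are induced paths with $\ell$ vertices. This family is admissible.

Put $R=\ell+2$ and $B=B_{n+R}(x)$. Let $\mathcal C$ be the set of vertices that lie outside $B$ or are joined to $B^c$ by an open path, and let
$$
S=\{y:\operatorname{dist}(y,\mathcal C)>R\}\subset B.
$$
If $x\notin S$, some vertex of $B_R(x)$ is connected to distance $n$. Hence $\mathbb P(x\notin S)\le\Delta^{R+1}\theta_n(p)\le1/2$, provided $c_1$ is large.

The event that $\mathcal C$ takes a given value depends only on the edges touching that set, and none of these edges touches $S$. Given $\mathcal C$ and the marks, the edges touching $S$ are therefore still independent with parameter $p$. It follows that
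$$
\mathbb E\big[1_{\{x\in S\}}\varphi_x(S,\mathcal P)\big]
=\mathbb E\Big[1_{\{x\in S\}}\sum_{(u,v)\in\partial S}\omega_{uv}1_{\{u\in W\}}2^{-N_u}\Big]. \tag{3.5}
$$
It suffices to bound (3.5) by $\frac12c_1\theta_n(p)$. Everything below depends on finitely many edges and marks.

*Step 1: pivotal wires.* Call a wire *pivotal* if $x$ is connected to $B^c$ and every open path from $x$ to $B^c$ meets the wire. For a pivotal wire $P$, let $J(P)$ be the number of other wires that meet every open path from $x$ to $P$.

Fix a simple open path from $x$, stopped when it reaches $B^c$. It meets each pivotal wire in a single segment, so we can list these wires as $P_1,P_2,\dots$ in order of appearance. Let $i<j$. An open path from $x$ to $P_j$ avoiding $P_i$ could be continued through $P_j$ and along the fixed path to $B^c$, still avoiding $P_i$. This is impossible, so $J(P_j)\ge j-1$. Consequently
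$$
\mathbb E\sum_{P\text{ pivotal}}2^{1-J(P)}\le4\,\mathbb P(x\text{ is connected to }B^c)\le4\theta_n(p). \tag{3.6}
$$

*Step 2: local modification.* Consider a configuration and a pair $(u,v)$ that contribute to the right side of (3.5). Then $\operatorname{dist}(v,\mathcal C)=\ell+2$. Choose, by a fixed rule, a geodesic $b_0,b_1,\dots,b_{\ell+2}=v$ with $\operatorname{dist}(b_i,\mathcal C)=i$, and put $P=(b_1,\dots,b_\ell)$. Modify the configuration as follows:

- open all edges of the geodesic;
- close every other edge touching $P$;
- mark the vertices of $P$ and unmark all their other neighbours.

This changes no edge touching $S$, no edge inside $\mathcal C$, and no mark on $S$ or on a neighbour of $S$.

In the new configuration $P$ is a wire, and $x$ is connected to $B^c$ through $u$, $v$ and the geodesic. The only open edge leaving the original set $\mathcal C$ is $b_0b_1$. So $P$ is pivotal.

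We claim that its value of $J$ in the new configuration satisfies
$$
J(P)\le N_u+1, \tag{3.7}
$$
where $N_u$ refers to the original configuration. Let $P'$ be a wire counted in $J(P)$. At most one such wire contains $u$ or $v$, so assume that $P'$ contains neither. It does not contain the unmarked vertex $b_{\ell+1}$ either.

Every simple open path from $x$ to $u$ in $S$ extends to $P$ through $v$ and $b_{\ell+1}$. Every such path therefore meets $P'$. Since $x,u\notin P'$, it runs through all of $P'$ and both its terminals. In particular $P'\subset S$, so the edges and marks that make it a wire were not modified. Thus $P'$ is an isthmus of the original configuration and is counted in $N_u$. This proves (3.7).

*Step 3: counting.* Let $M=M(\Delta,\ell)$ bound the total number of vertices and oriented edges within distance $3$ of a path with $\ell$ vertices. Given the new configuration and $P$, there are at most $M2^M$ possibilities for the original configuration and $(u,v)$. The probability of the original configuration is at most $p_0^{-M}$ times that of the new one. By (3.7) and (3.6), the quantity (3.5) is at most $4M(2/p_0)^M\theta_n(p)$, as required. ∎

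### 3.3 Decoupling the Finite Volume from its Complement

For $\kappa\in[0,1]$, let $\omega^\kappa_e=\max(\omega_e,\kappa)$ and set
$$
\tau(x,y)=\mathbb E\,\Phi_{\omega^\kappa}(x,y).
$$
Under Assumption H($\kappa$), we have $A_\Lambda-z\in\mathcal A(\omega^\kappa)$ whenever $\operatorname{Im}z>0$. So $\tau$ bounds the fractional moments appearing in Theorem 2.5.

**Proposition 3.5.** *Let $x\in S\subset B_{r-2}(x)$ and let $\mathcal P$ be admissible. There is $c_2=c_2(\Delta,r,\rho)$ such that, for all $y\notin B_r(x)$,*
$$
\tau(x,y)\le c_0\sum_{(u,v)\in\partial S}a(u,v)\,\tau(v,y)+c_2\kappa^s\sum_{v\in B_r(x)}\tau(v,y). \tag{3.8}
$$

**Proof.** *Step 1: removing the weak bonds.* Let $w$ be the weight equal to $\omega$ on the edges touching $S$, and to $\omega^\kappa$ elsewhere. Given $K\in\mathcal A(\omega^\kappa)$, set its entries to zero on the closed edges touching $S$. This gives $K^\circ\in\mathcal A(w)$, with Green function $G^\circ$.

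The entries of $K-K^\circ$ are bounded by $\kappa$ and supported in $B'=B_{r-1}(x)$. Write $G=G^\circ-G(K-K^\circ)G^\circ$, and expand the last factor by (3.4) with $\sigma=B'$. Then $G(x,y)-G^\circ(x,y)$ is a sum of boundedly many terms, each of modulus at most
$$
\kappa\,|G(x,x')|\,|G^\circ(x'',u)|\,|G_{(B')^c}(v,y)|,\qquad x',x''\in B',\quad(u,v)\in\partial B'.
$$
Take the power $s$ and average over the potential in $B'$, using the Cauchy–Schwarz inequality and Lemma 3.1. We obtain
$$
\Phi_{\omega^\kappa}(x,y)\le\Phi_w(x,y)+c_2\kappa^s\sum_{v\in B_r(x)}\Phi_{\omega^\kappa}(v,y). \tag{3.9}
$$

*Step 2: expansion along the tree.* For $u$ in a piece, let $\Sigma_u$ be the union of the pieces and isthmuses on the path of the tree from the root to the piece of $u$. Let $\Sigma_u^+$ be the union of $\Sigma_u$ and all other isthmuses attached to its pieces. We call the latter *side isthmuses*.

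Apply Lemma 3.3(i) with $\sigma$ equal to the root piece. An open edge leaving this piece either belongs to $\partial S$ or enters an isthmus. In the first case we stop. In the second case we apply Lemma 3.3(ii) to the isthmus, whose near terminal has been removed, and arrive at its far terminal. We then repeat the procedure in the next piece.

Each branch of this expansion stops at an open edge $(u,v)\in\partial S$ with $u\in W$, and each such edge is reached exactly once. At that point $\Sigma_u$ has been removed and the accumulated factor is $c_0(c_0\lambda_\ell)^{N_u}$. Each side isthmus is now attached to the rest by a single edge, so Lemma 3.3(iii) removes it. By (3.3),
$$
\Phi_w(x,y)\le c_0\sum_{(u,v)\in\partial S}\omega_{uv}1_{\{u\in W\}}\,2^{-N_u}\,\Phi_{w\setminus\Sigma_u^+}(v,y). \tag{3.10}
$$

*Step 3: averaging over the percolation.* Fix $(u,v)\in\partial S$. On the event $\{\omega_{uv}=1,\ u\in W\}$, let $\mathcal R(\omega)$ record the set $\Sigma_u^+$ and the states of all edges touching it. Consider a possible value $(\Sigma,\zeta)=\mathcal R(\omega_0)$.

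The open edges from $\Sigma$ to $S\setminus\Sigma$ are exactly the far end edges of the side isthmuses of $\omega_0$. These edges are bridges, so their outer endpoints $t_1,\dots,t_k$ are distinct. Let $\mathcal N$ be the event that no two of the $t_i$ are joined by an open path in $S\setminus\Sigma$. We claim that
$$
\{\mathcal R=(\Sigma,\zeta)\}=\{\omega=\zeta\text{ on the edges touching }\Sigma\}\cap\mathcal N, \tag{3.11}
$$
and that $N_u$ is constant on this event.

The left side is contained in the right side, because $\Sigma$ is connected and the open edges from $\Sigma$ to $S\setminus\Sigma$ are bridges. Conversely, let $\omega$ belong to the right side. Then every open cycle in $S$ that meets $\Sigma$ stays in $\Sigma$, and the same is true for $\omega_0$. Hence the two configurations have the same bridges among the open edges of $S$ touching $\Sigma$.

Next, an open path of $\mathcal P$ that lies in $S$ and meets $\Sigma$ is contained in $\Sigma$, since no $t_i$ belongs to a path of $\mathcal P$. Whether such a path is a wire, and what its terminals are, can be read from $\zeta$. So $\omega$ and $\omega_0$ have the same isthmuses meeting $\Sigma$. The components of $\Sigma$ minus these isthmuses have no open edge to $S\setminus\Sigma$, so they are pieces in both configurations. The set $\Sigma_u^+$ and the number $N_u$ are therefore the same for both, which proves the claim.

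Both $\mathcal N$ and $\Phi_{w\setminus\Sigma}(v,y)$ depend only on the edges not touching $\Sigma$. The event $\mathcal N$ is decreasing. The function $\Phi_{w\setminus\Sigma}(v,y)$ is bounded and increasing in $\omega$, and it is at most $\Phi_{\omega^\kappa}(v,y)$. By (3.11), independence and Harris' inequality [Gr],
$$
\mathbb E\big[1_{\{\mathcal R=(\Sigma,\zeta)\}}\Phi_{w\setminus\Sigma}(v,y)\big]\le\mathbb P\big(\mathcal R=(\Sigma,\zeta)\big)\,\tau(v,y).
$$
Multiply by $2^{-N_u}$ and sum over $(\Sigma,\zeta)$. This bounds the expectation of the $(u,v)$ term in the sum (3.10) by $a(u,v)\tau(v,y)$. Together with (3.9), it gives (3.8). ∎

### 3.4 Iteration

We now prove Theorem 2.5. Put
$$\varepsilon=\frac1{8c_0c_1},$$
which depends only on $\Delta$, $\rho$ and $p_0$. Suppose that $\theta_n(p)<\varepsilon$. Set $r=n+\ell+4$, and choose $\kappa\in(0,1]$ with $c_2\kappa^s\Delta^{r+1}\le1/8$.

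By Propositions 3.4 and 3.5, for each $x$ there are numbers $k(x,v)\ge0$ with $\sum_vk(x,v)\le1/4$ such that
$$
\tau(x,y)\le\sum_{v\in B_r(x)}k(x,v)\,\tau(v,y)\qquad\text{for all }y\notin B_r(x).
$$
For $y\in B_r(x)$ we use the bound $\tau\le c_0$.

Define $\mu$ by $e^{\mu r}=2$. For a finite set $Y$ and a number $m\ge1$, put
$$
h(x,y)=\min\big(e^{\mu\operatorname{dist}(x,y)},m\big),\qquad\chi=\sup_x\sum_{y\in Y}h(x,y)\tau(x,y)<\infty .
$$
For $v\in B_r(x)$ we have $h(x,y)\le2h(v,y)$. Hence $\chi\le2c_0\Delta^{r+1}+\chi/2$, that is, $\chi\le4c_0\Delta^{r+1}$. Letting $m\to\infty$ and $Y\uparrow\mathcal V$ proves Theorem 2.5. ∎

### 3.5 From Resolvents to Dynamics

The last step is the eigenfunction correlator argument of [A], see also [AW]. We include it because our graph and our operator $A$ are general.

Let $I$ be a bounded interval containing the spectra of all the $H_\Lambda$. Fix a finite $\Lambda$ and distinct $x,y\in\Lambda$. Let $\Pi_j$ be the spectral projections of $H_\Lambda$, with eigenvalues $E_j$, and set
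$$
Q_\Lambda(x,y)=\sum_j|\Pi_j(x,y)|,\qquad Q^s_\Lambda(x,y)=\sum_j\Pi_j(x,x)^{1-s}|\Pi_j(x,y)|^s .
$$
Since $|\Pi_j(x,y)|^2\le\Pi_j(x,x)\Pi_j(y,y)$, the arithmetic–geometric mean inequality gives
$$
2Q_\Lambda(x,y)\le Q_\Lambda^s(x,y)+Q_\Lambda^s(y,x). \tag{3.12}
$$

The rational function
$$
g(z)=\frac{(H_\Lambda-z)^{-1}(y,x)}{(H_\Lambda-z)^{-1}(x,x)}=-\sum_{x'\sim x}(H_{\Lambda\setminus\{x\}}-z)^{-1}(y,x')\,A(x',x)
$$
does not depend on $V_x$. Whenever $\Pi_j(x,x)>0$, it takes the value $\Pi_j(y,x)/\Pi_j(x,x)$ at $E_j$. Thus $Q_\Lambda^s(x,y)=\int_I|g|^s\,d\nu_x$, where $\nu_x$ is the spectral measure of $\delta_x$.

By spectral averaging, the integral of $\nu_x$ over $V_x\in\mathbb R$ is Lebesgue measure [AW]. Using Fatou's lemma to reach real energies, Theorem 2.5 gives
$$
\mathbb E\,Q^s_\Lambda(x,y)\le\|\rho\|_\infty\int_I\mathbb E|g(E)|^s\,dE\le\|\rho\|_\infty|I|\sum_{x'\sim x}\tau(x',y). \tag{3.13}
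$$

For continuous $f$, the operators $f(H_\Lambda)$ converge strongly to $f(H)$ along an exhaustion $\Lambda\uparrow\mathcal V$. The supremum over $f$ in statement 3 is therefore at most $\liminf Q_\Lambda(x,y)$. By (3.12), (3.13) and Fatou's lemma, its expectation is at most
$$
\tfrac12\|\rho\|_\infty|I|\Big(\sum_{x'\sim x}\tau(x',y)+\sum_{y'\sim y}\tau(x,y')\Big).
$$
Statement 3 now follows from Theorem 2.5, since the term $y=x$ is at most $1$.

In particular, almost surely and for every $x$,
$$
\sum_ye^{\mu\operatorname{dist}(x,y)}\sup_{t\in\mathbb R}|\langle\delta_y,e^{-itH}\delta_x\rangle|^2<\infty .
$$
This gives statement 2. By the RAGE theorem [AW], it also shows that every $\delta_x$ lies in the pure point subspace of $H$, which is statement 1. Theorem 2.1 is proved. ∎
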